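\documentclass{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\EL}{EL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Minimal surfaces of index one]{Minimal Surfaces of Morse Index One in $\HH^2\times\R$ with Prescribed Conformal Type}
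\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any compact Riemann surface and let $D\subset X$ be finite and nonempty. We construct a complete conformal minimal immersion
\[
\Psi:X\backslash D\to\HH^2\times\R
\]
with finite total curvature and Morse index one. Every larger index occurs as well, while index zero is possible only on $\C$. Thus the index places no restriction on the genus, the number of ends or the conformal structure of an unstable surface, in contrast with $\R^3$. The main tool is a formula that computes the index, when the height differential is large, from a minimal spanning tree of its zeros. The formula also yields properly embedded horizontally degenerate minimal surfaces with any number $k\geq3$ of vertical planar ends, which solves a problem of Mart\'in, Mazzeo and Rodr\'iguez.
\end{abstract}

\maketitle
\tableofcontents

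\section{Introduction}\label{sec:intro}

By a theorem of Han, Tam, Treibergs and Wan \cite{HTTW}, every nonconstant polynomial quadratic differential is the Hopf differential of a harmonic diffeomorphism from $\C$ onto an ideal polygon in $\HH^2$. These are the \emph{Scherk maps}. Gupta \cite{Gupta} used such behavior at punctures to extend Wolf's parameterization of Teichm\"uller space \cite{Wolf} to crowned surfaces. Huang \cite{Huang} and Li, Liu and Xu \cite{LLX} constructed, under symmetry assumptions, harmonic maps to $\HH^2$ with Scherk asymptotics from punctured surfaces of any genus. Such maps crush the handles of their domain.

One motivation in \cite{LLX} comes from complete minimal surfaces of finite total curvature in $\HH^2\times\R$. These are proper, are conformally punctured compact surfaces, and have ends asymptotic to ideal polygons \cite{HR,HNST,HMR}. Horizontal catenoids and $k$-noids were found by Pyo \cite{Pyo} and Morabito--Rodr\'iguez \cite{MoR}. Mart\'in, Mazzeo and Rodr\'iguez \cite{MMR} obtained every genus, with many ends, and Castro-Infantes and Manzano \cite{CM} obtained genus one with at least three ends. In the recent account \cite{CR}, examples of positive genus with one or two ends are listed as expected.

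A basic question is how far the second variation of area controls such a surface. In $\R^3$ the control is very strong. For complete orientable minimal surfaces, finite index is equivalent to finite total curvature \cite{FC}. The catenoid and Enneper's surface are the only ones of index one \cite{LR}, and a surface of genus $g$ with $k$ ends has index at least $(2g+4k-5)/3$ \cite{ChM}. In $\HH^2\times\R$ there are area-minimizing surfaces of every topological type \cite{Cos}, but finite total curvature excludes this flexibility. It implies finite index \cite{BS}, and a stable orientable surface of finite total curvature is a vertical plane or a graph over a domain bounded by geodesics \cite{MPR,MR}. In particular it is conformally $\C$. Moreover, horizontal catenoids have index one \cite{MMR}. Up to this point the two theories are parallel.

We show that they separate completely at index one.

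\begin{theorem}[Main theorem]\label{thm:main}
Let $X$ be a compact Riemann surface, let $D\subset X$ be finite and nonempty, and let $m\geq1$. Then there is a complete proper conformal minimal immersion
\[
\Psi=(F,h):X\backslash D\to\HH^2\times\R
\]
with finite total curvature and Morse index exactly $m$. Its only $L^2$ Jacobi fields are those induced by vertical translations.
\end{theorem}

This determines the possible indices for every conformal type: all $m\geq0$ on $\C$, and all $m\geq1$ on every other punctured compact surface. The surfaces are immersed, and we do not claim that they are embedded.

Our second result concerns embedded surfaces. A minimal surface symmetric across a horizontal plane is \emph{horizontally degenerate} if it has a nonzero decaying Jacobi field that is even under the reflection. Nondegeneracy is the hypothesis of the gluing and smoothness theorems of \cite{MMR}, and the construction of a degenerate surface is posed there as an open problem \cite[Section 1]{MMR}.

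\begin{theorem}\label{thm:embedded}
For every $k\geq2$ there is a connected family of properly embedded minimal surfaces in $\HH^2\times\R$, of genus zero and finite total curvature, with $k$ vertical planar ends and a horizontal plane of symmetry, in which each index $1,\dots,k-1$ occurs. If $k\geq3$, the family contains a horizontally degenerate surface.
\end{theorem}

\begin{remark}
The map $F$ in Theorem \ref{thm:main} is harmonic with meromorphic Hopf differential. Unlike \cite{Huang,LLX}, we assume no symmetry and we do not prescribe the asymptotic polygons. For $m=1$ the Jacobian of $F$ has exactly two nodal domains, whatever the genus. See Remark \ref{rem:nodal}.
\end{remark}

Here is an outline of the proof. A minimal surface is encoded by its height differential $\theta$ and a sign at each zero of $\theta$, which records whether the normal points up or down. For large $\theta$, the Jacobi operator has one potential well at each zero, and each well carries a zero mode. Interactions between wells of the same sign are stabilizing, and those between wells of opposite signs are destabilizing. They decay exponentially with the distance, so only the edges of a minimal spanning tree matter. The index is the number of its edges that join opposite signs. This is in the spirit of the multiple-well analysis of Helffer and Sj\"ostrand \cite{HS}, although we use only the Birman--Schwinger principle and Agmon estimates.

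We then design a flat surface with handles whose spanning tree has no such edge. Its positive and negative parts meet in one small copy of Enneper's surface, which supplies the single unstable direction. The end of Enneper's surface has multiplicity three, so two positive chains of zeros and one negative chain can be placed over the same region of $\HH^2$. Long bands between the chains create the handles. If the bands are long enough, the flat surface embeds conformally in $X\backslash D$ by a theorem of Ioffe and Kahn--Pilgrim--Thurston \cite{KPT}. Runge approximation makes the differential meromorphic on $X$. This creates zeros whose positions we cannot control, but we are free to choose their signs.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} describes the representation by signed differentials and the two local models. The index formula is proved in Section \ref{sec:index}. Section \ref{sec:flat} constructs the differential on $X$, and Section \ref{sec:proof} solves the period problem and finishes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:embedded} is proved in Section \ref{sec:noids}. Appendix \ref{app:decay} contains the estimates for the sinh-Gordon equation, and Appendix \ref{app:hess} gives an upper bound for the index.

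\section{Preliminaries}\label{sec:prelim}

We write $\Sigma=X\backslash D$, where $X$ has genus $g$ and $D$ consists of $k\geq1$ points. The curvature of $\HH^2$ is $-1$.

\subsection{Harmonic maps and minimal surfaces}

\begin{definition}
A \emph{signed differential} on $\Sigma$ is a meromorphic $1$-form $\theta$ on $X$, with poles exactly at $D$ and all of order at least two, together with a sign $\varepsilon_p\in\{1,-1\}$ at each point $p$ of its zero set $Z$. We assume $Z\neq\varnothing$ and write $\deg Z$ for the number of zeros counted with multiplicity.
\end{definition}

Locally $\theta=\dd\zeta$ with $\zeta=x+\ii y$. The symbols $\nabla$, $\Delta$, the distance $d$ and the area $\mu$ refer to the complete flat metric $|\theta|^2$. A \emph{saddle connection} is a straight segment between zeros with no zero in its interior.

The following lemma is essentially known; compare \cite{LM} and \cite[Lemma A.1]{LLX}. A proof is included in Appendix \ref{app:decay}.

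\begin{lemma}\label{lem:omega}
For every signed differential there is a unique solution of
\begin{equation}\label{eq:sg}
\Delta\omega=\sinh\omega\cosh\omega\quad\text{on }\Sigma\backslash Z
\end{equation}
such that $\omega+\varepsilon_p\log|\theta/\dd z|$ is smooth in a coordinate $z$ near each $p\in Z$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item For $r>0$ we have $|\omega|+|\nabla\omega|\leq C(r)\e^{-d(\cdot,Z)/2}$ wherever $d(\cdot,Z)\geq r$.
\item On an open set where two signed differentials agree, the difference of their solutions is smooth and its absolute value is subharmonic.
\item The solution depends continuously on $\theta$ under locally uniform convergence, provided that zeros converge to zeros of the same sign.
\end{enumerate}
\end{lemma}

Identify $\mathrm{PSL}_2(\R)$ with the bundle of oriented orthonormal frames $(e_1,e_2)$ of $\HH^2$. Let $E_1,E_2$ generate the translations in the directions $e_1,e_2$, and let $E_3$ generate the rotation. Equation \eqref{eq:sg} is the integrability condition for
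\begin{equation}\label{eq:frame}
\mathcal F^{-1}\dd\mathcal F=\Omega:=\cosh\omega\dd x\,E_1+\sinh\omega\dd y\,E_2+(\omega_x\dd y-\omega_y\dd x)E_3 .
\end{equation}
Near $p\in Z$, the form $\Omega$ becomes smooth after the frame is rotated through the angle $\varepsilon_p\arg(\theta/\dd z)$. Hence there is no monodromy around $p$, and the base point $F$ of the frame $\mathcal F$ extends smoothly across $p$. Note that $\Omega$ is invariant under
\begin{equation}\label{eq:mirror}
(x,y,\omega)\mapsto(x,-y,-\omega).
\end{equation}

The next proposition is the usual representation of minimal surfaces in $\HH^2\times\R$; see \cite{HR,HST}.

\begin{proposition}\label{prop:rep}
Suppose that $\im\theta$ is exact and that $\Omega$ has trivial monodromy. Then $\Psi=(F,y)$ is a complete proper conformal minimal immersion of $\Sigma$ with total curvature $-2\pi\deg Z$. The vertical component of its normal is $\nu=\tanh\omega$, and its second variation of area is
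\begin{equation}\label{eq:Q}
Q(f)=\int_\Sigma\big(|\nabla f|^2+f^2-Vf^2\big)\dd\mu,\qquad V=\frac{2|\nabla\omega|^2}{\cosh^2\omega}.
\end{equation}
\end{proposition}

\begin{proof}
We have $F_x=\cosh\omega\,e_1$ and $F_y=\sinh\omega\,e_2$, and \eqref{eq:frame} gives $\nabla_xF_x+\nabla_yF_y=0$. Thus $F$ is harmonic, with $\Hopf(F)=\theta^2/4$. The induced metric of $\Psi$ is $\cosh^2\omega\,|\theta|^2$. It is conformal, complete, and smooth and positive across $Z$. Its curvature form is
\[
K\dd A=-\Delta\log\cosh\omega\dd\mu=-\big(\tfrac12V+\sinh^2\omega\big)\dd\mu .
\]
By Lemma \ref{lem:omega}(a) and Stokes' theorem, the integral is $-2\pi\deg Z$. Properness follows from \cite{HNST,HMR}. Finally, the Gauss equation $K=-\nu^2-\frac12|A|^2$ gives $|A|^2\dd A=V\dd\mu$, and $\mathrm{Ric}(N,N)\dd A=(\nu^2-1)\dd A=-\dd\mu$.
\end{proof}

The form $Q$ makes sense for every signed differential. We consider it on the completion $\mathcal H$ of $C_c^\infty(\Sigma)$ for the norm $(\int(|\nabla f|^2+f^2)\dd\mu)^{1/2}$. The $2$-form $V\dd\mu$ is smooth and $V$ tends to zero at infinity. So $Q$ has finite index $\Ind$ and finite nullity $\Nul$, and its null space consists of the $L^2$ Jacobi fields. This space contains $\nu$, since $\Delta\nu=(1-V)\nu$. Appendix \ref{app:hess} proves the following bound.

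\begin{proposition}\label{prop:upper}
Every signed differential satisfies $\Ind+\Nul\leq\deg Z+g$.
\end{proposition}

\subsection{The Scherk and Enneper models}

A \emph{Scherk model} is $\theta=z^l\dd z$ on $\C$, with $l\geq1$ and a sign $\varepsilon$ at the origin. By uniqueness $\omega$ is radial, and $\varepsilon\omega>0$ by the maximum principle. Up to an isometry, $F$ is the Scherk map with Hopf differential $z^{2l}\dd z^2/4$.

The \emph{Enneper model} with parameter $a>0$ is $\theta=a(z^2+1)\dd z$ on $\C$, with sign $\pm1$ at $\pm\ii$. We denote its solution by $\omega_a$ and put $\zeta=a(z^3/3+z)$. By uniqueness, $\omega_a(\bar z)=-\omega_a(z)$. For small $a$, the set $\{|\zeta|\geq1\}$ is a triple cover of the exterior of the unit disk, and it contains six rays on which $x=0$. By Lemma \ref{lem:omega}(a), the transport defined by \eqref{eq:frame} converges along each of them.

\begin{lemma}\label{lem:enneper}
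The Enneper model has $\Ind=\Nul=1$. As $a\to0$, the transport from the infinite end of one of the six rays to the infinite end of any other tends to the identity.
\end{lemma}

\begin{proof}
If $Q\geq0$, then $|\nu|$ would be a nonnegative Jacobi field with zeros, which is impossible. Hence $\Ind\geq1$ and $\Nul\geq1$, and Proposition \ref{prop:upper} gives equality.

On the upper half plane, the maximum principle gives $0<\omega_a\leq\log|(z+\ii)/(z-\ii)|$. Therefore $\omega_a\to0$ in $C^1$ on $\{|\zeta|\geq1\}$. Join the two rays by an arc of $\{|\zeta|=1\}$. By dominated convergence, the transport along the resulting path tends to $\exp(E_1\int\dd x)$, which is the identity.
\end{proof}

\subsection{Other auxiliary results}

The extremal length $\EL_S[C]$ of a closed multicurve $C$ on a Riemann surface $S$ is the supremum of $\ell^2/A$ over Borel conformal metrics. Here $A$ is the area and $\ell$ is the infimum of the length in the homotopy class of $C$.

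\begin{theorem}[{Ioffe; Kahn--Pilgrim--Thurston \cite[Theorem 1]{KPT}}]\label{thm:kpt}
Let $f:R\to S$ be an orientation-preserving topological embedding of connected Riemann surfaces of finite topological type, whose image is not contained in a disk or a once-punctured disk. If $\EL_S[f(C)]\leq\EL_R[C]$ for all simple closed multicurves $C$ in $R$, then $f$ is homotopic to a conformal embedding.
\end{theorem}

\begin{theorem}[Runge's theorem, see \cite{Royden}]\label{thm:runge}
Let $K\subset\Sigma$ be compact, and suppose that every component of $X\backslash K$ meets $D$. Then every function holomorphic near $K$ is a uniform limit on $K$ of meromorphic functions on $X$ with poles in $D$. These can be chosen to agree with it to a given order at finitely many points of $K$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 2.16]{LLX}}]\label{lem:curve}
If a curve of length $\ell$ in $\HH^2$ has total absolute geodesic curvature at most $A<1$, then its endpoints are at distance at least $(1-A)\ell$.
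\end{lemma}

\section{A spanning tree formula for the index}\label{sec:index}

In this section $\theta$ is a signed differential, except that we allow one double zero $o$ to carry no sign. If $o$ is present, we fix $a>0$ and a coordinate $w$ at $o$ with $\theta=w^2\dd w$.

We consider signed differentials $\theta_\lambda$, for $\lambda\to\infty$, with the following properties.
\begin{itemize}
\item They have the same polar divisor as $\theta$, and $\theta_\lambda/\lambda\to\theta$.
\item Each signed zero of $\theta$ is the limit of a zero of $\theta_\lambda$ with the same order and sign. We denote both by the same letter.
\item On a fixed neighborhood of $o$, there are coordinates $w_\lambda\to w$ such that
\begin{equation}\label{eq:split}
\theta_\lambda=\lambda\big(w_\lambda^2+(a/\lambda)^{2/3}\big)\dd w_\lambda .
\end{equation}
In the coordinate $z=(\lambda/a)^{1/3}w_\lambda$ this is the Enneper model, and the two zeros have the signs of that model.
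\end{itemize}
We call $\theta_\lambda$ an \emph{expansion} of $\theta$. From now on $Z$ and $d$ refer to $\theta$, while $\omega,\nu,V,\Delta,\mu$ and the distance $d_\lambda$ refer to $\theta_\lambda$.

Let $T$ be a tree with vertex set $Z$, and write $|e|=d(p,q)$ for an edge $e=pq$. A pair of signed zeros has \emph{positive} type if the signs agree and \emph{negative} type otherwise. The edges of $T$ at $o$ are declared positive. The other pairs containing $o$ have no type.

\begin{definition}
The tree $T$ is \emph{adapted} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item Each edge $e$ is realized by a saddle connection of length $|e|$. For an edge $op$, this is the only shortest path from $o$ to $p$, and it leaves $o$ into $\{\varepsilon_p\im w>0\}$.
\item If $p,q$ are not adjacent and $e$ lies on the path in $T$ between them, then either $|e|<d(p,q)$, or $e$ and $\{p,q\}$ have the same type.
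\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:index}
Suppose that $T$ is adapted and has $b$ negative edges. For all large $\lambda$, the differential $\theta_\lambda$ has nullity one. Its index is $b$ if $o$ is absent and $b+1$ if $o$ is present.
\end{theorem}

\begin{corollary}\label{cor:mst}
Let $\theta$ be a signed differential for which no positive pair of zeros is at the same distance as a negative pair. For all large $\lambda$, the index of $\lambda\theta$ is the number of negative edges in a minimal spanning tree of $(Z,d)$.
\end{corollary}

\begin{proof}
Removing an edge $e$ from a minimal spanning tree divides $Z$ into two parts, and $e$ is a shortest pair joining them. This gives (T2). It also gives (T1), because a zero in the interior of a shortest path would produce a shorter pair joining the two parts.
\end{proof}

The rest of the section proves Theorem \ref{thm:index}. Choose $r>0$ such that the $d$-balls of radius $3r$ around the zeros are disjoint cones. For large $\lambda$, the region of radius $2r\lambda$ around each $p\in Z$ is a piece of a Scherk or Enneper model. At $o$, this region means $\{|\zeta|<2r\lambda\}$ in the model. We mark quantities of the model by the subscript $\infty$. By Lemma \ref{lem:omega}(a),(b) and interior estimates, there is $\kappa>0$ such that
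\begin{equation}\label{eq:model}
\omega-\omega_\infty=O(\e^{-\kappa\lambda})\quad\text{in $C^1$ on the region of radius }r\lambda .
\end{equation}
Near the zeros, derivatives are taken in the coordinate $z$ of the model.

Fix $\eta>0$, small in terms of $r$, $\kappa$ and the geometry of $\theta$. In particular we require $\eta<1/6$, and $(1+2\eta)|e|<(1-2\eta)d(p,q)$ whenever $|e|<d(p,q)$. Choose a fixed radius so large that the regions $U_p$ of that radius satisfy $V,V_\infty\leq\eta$ outside $U=\bigcup_pU_p$. The constants $c,C>0$ below may depend on $\eta$, but not on $\lambda$. The operator
\[
P=-\Delta+1-V\mathbf 1_{\Sigma\backslash U}
\]
is positive definite and has a positive symmetric Green kernel $G$.

\begin{lemma}\label{lem:green}
For large $\lambda$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item $G(z,z')\leq C\e^{-(1-\eta)d_\lambda(z,z')}$ if $d_\lambda(z,z')\geq1$.
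\item $G\geq c$ on $U_p\times U_p$.
\item $G\geq c\,\e^{-(1+2\eta)\lambda|e|}$ on $U_p\times U_q$ for each edge $e=pq$ not containing $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every ball of fixed radius is isometric to a ball in the plane or in one of finitely many models. Thus local elliptic and Harnack estimates hold uniformly in $\lambda$.

If $\psi$ is bounded and $(1-\eta)$-Lipschitz, integration by parts gives Agmon's inequality \cite{Agmon}
\[
\int\e^{2\psi}fPf\dd\mu\geq\big((1-\eta)-(1-\eta)^2\big)\int\e^{2\psi}f^2\dd\mu .
\]
Taking for $\psi$ the truncations of $(1-\eta)d_\lambda(\cdot,z')$ and using local estimates, we obtain (a). Part (b) follows by comparison with the Dirichlet Green function of $-\Delta+1$ on a fixed larger region.

For (c), the saddle connection of $e$ persists for $\theta_\lambda$. Put $\beta^2=(1+\eta)^2-1$. Along the connection there is a flat rectangle $\{0<s<\ell,\ |t|<\pi/(2\beta)\}$, with $\ell=\lambda|e|(1+o(1))$, whose ends are at bounded distance from $p$ and $q$. The function
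\begin{equation}\label{eq:barrier}
v=\frac{\sinh\big((1+\eta)(\ell-s)\big)}{\sinh\big((1+\eta)\ell\big)}\cos(\beta t)
\end{equation}
satisfies $\Delta v=v$, hence $Pv\leq0$. It vanishes on three sides and is at most $1$ on the fourth. For $z\in U_p$, part (b), Harnack's inequality and the maximum principle give $G(z,\cdot)\geq cv$. Evaluate this at $(\ell-1,0)$ and apply Harnack's inequality again.
\end{proof}

Let $\alpha$ be the signed measure $\nu V\dd\mu$ on $U$. For $p\neq o$, \eqref{eq:model} shows that $\varepsilon_p\nu\geq c$ on $U_p$ and $c\leq|\alpha|(U_p)\leq C$. The Jacobi equation for $\nu$ reads
\begin{equation}\label{eq:nu}
\nu(z)=\int_UG(z,z')\dd\alpha(z').
\end{equation}
Let $u$ be the contribution of $U_o$ to this integral, with $u=0$ if $o$ is absent. Since $\alpha$ changes sign on $U_o$, the sign of $u$ needs a separate argument.

\begin{lemma}\label{lem:field}
If $e=op$ is an edge of $T$, then $\varepsilon_pu\geq c\,\e^{-(1+2\eta)\lambda|e|}$ on $U_p$ for large $\lambda$.
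\end{lemma}

\begin{proof}
We may assume $\varepsilon_p=1$. On $B=\{|\zeta|<r\lambda\}$ in the Enneper model, solve
\[
P_\infty u_0=\nu_\infty V_\infty\mathbf 1_{U_o},\qquad u_0|_{\partial B}=0 .
\]
Then $u_0$ is odd under $z\mapsto\bar z$, is positive on the upper half of $B$, and satisfies $|u_0|\leq C\e^{-(1-\eta)|\zeta|}$. Its inward normal derivative $j$ is therefore positive on the upper half of $\partial B$, negative on the lower half, and $O(\e^{-(1-\eta)r\lambda})$. Extend $u_0$ by zero and compute $Pu_0$ as a distribution. Outside $B$ this gives
\[
u=\int_{\partial B}Gj\dd s+\int_{U_o}G\,(\nu V-\nu_\infty V_\infty)\dd\mu+\int_{B\backslash U_o}G\,(V-V_\infty)u_0\dd\mu .
\]
By \eqref{eq:model} and Lemma \ref{lem:green}(a), the last two terms are $O(\lambda^2\e^{-\kappa\lambda-(1-2\eta)\lambda|e|})$ on $U_p$.

By (T1), the closed lower half of the $d$-circle of radius $r$ around $o$ is at distance at least $|e|-r+\kappa'$ from $p$, for some $\kappa'>0$. Hence the lower half of $\partial B$ contributes $O(\lambda\e^{-(1-2\eta)\lambda(|e|+\kappa')})$.

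The segment from $o$ to $p$ makes a definite angle with the line of symmetry. The barrier \eqref{eq:barrier} along its part in $B$, followed by the Harnack and Hopf lemmas at unit scale, gives $j\geq c\,\e^{-(1+\eta)r\lambda}$ on a unit arc where the segment crosses $\partial B$. The same barrier along the rest of the segment gives $G\geq c\,\e^{-(1+2\eta)\lambda(|e|-r)}$ between this arc and $U_p$. So the upper half of $\partial B$ contributes at least $c\,\e^{-(1+2\eta)\lambda|e|}$. As $\kappa$ and $\kappa'$ do not depend on $\eta$, this term dominates when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Equip $\mathcal H$ with the inner product defined by $P$, and let $J:\mathcal H\to L^2(U,V\dd\mu)$ be the restriction. Then $Q$ is the quadratic form of $1-J^*J$. It has the same index and nullity as the form of $1-JJ^*$, which is
\[
I(f)=\int_Uf^2V\dd\mu-\iint_{U\times U}G(z,z')\,(fV)(z)\,(fV)(z')\dd\mu\dd\mu .
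\]
This is the Birman--Schwinger principle.

First let $f=\nu\phi$ be supported in the union of the $U_p$ with $p\neq o$. Substituting \eqref{eq:nu} in the first integral, we obtain $I(f)=\sum_{p\neq o}I_p+\sum_{\{p,q\}}I_{pq}$, where the second sum is over pairs of distinct points of $Z$, and for $p,q\neq o$,
\begin{align*}
I_p&=\tfrac12\iint_{U_p\times U_p}G(z,z')\big(\phi(z)-\phi(z')\big)^2\dd|\alpha|\dd|\alpha|,\\
I_{pq}&=\varepsilon_p\varepsilon_q\iint_{U_p\times U_q}G(z,z')\big(\phi(z)-\phi(z')\big)^2\dd|\alpha|\dd|\alpha|,\\
I_{op}&=\int_{U_p}\phi^2\,\varepsilon_pu\dd|\alpha| .
\end{align*}
Let $c_p$ and $v_p$ be the mean and variance of $\phi$ on $U_p$ for the normalized measure $|\alpha|$. Put $c_o=v_o=0$ and $D_{pq}=v_p+v_q+(c_p-c_q)^2$. Lemmas \ref{lem:green} and \ref{lem:field} give
\begin{equation}\label{eq:terms}
I_p\geq cv_p,\qquad|I_{pq}|\leq C\e^{-(1-2\eta)\lambda d(p,q)}D_{pq},\qquad\pm I_e\geq c\,\e^{-(1+2\eta)\lambda|e|}D_e ,
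\end{equation}
where $e$ is an edge of $T$ and $\pm$ is its type. Define
\[
\mathcal N(f)=\sum_pv_p+\sum_{e=pq\in T}\e^{-(1+2\eta)\lambda|e|}(c_p-c_q)^2 .
\]
This form is positive definite if $o$ is present. Otherwise its kernel is $\R\nu$.

Let $\mathcal A_+$ be the subspace on which $c_p=c_q$ for every negative edge $pq$. It has codimension $b$. Let $\mathcal A_-$ be the subspace on which all $v_p$ vanish and $c_p=c_q$ for every positive edge. Its dimension is $b$ if $o$ is present and $b+1$ otherwise. We claim that, for large $\lambda$,
\begin{equation}\label{eq:claim}
\pm I\geq c\,\mathcal N\quad\text{on }\mathcal A_\pm .
\end{equation}
On $\mathcal A_+$, the terms $I_p$ and the positive edges contribute at least $c\,\mathcal N$, and the other positive pairs contribute nonnegatively. For each remaining pair, (T2) shows that $c_p-c_q$ is a sum of differences across edges strictly shorter than $d(p,q)$. By \eqref{eq:terms} and the choice of $\eta$, such a pair contributes $o(1)\mathcal N$. On $\mathcal A_-$ the same argument applies with the types exchanged. This proves \eqref{eq:claim}.

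If $o$ is absent, \eqref{eq:claim} gives $\Ind\geq b$ and $\Ind+\Nul\leq b+1$. Since $\Nul\geq1$, we are done.

Suppose that $o$ is present. By \eqref{eq:model}, Lemma \ref{lem:green}(a) and the maximum principle, $G-G_\infty\to0$ uniformly on $U_o\times U_o$. Identify $L^2(U_o,V\dd\mu)$ with $L^2(U_o,\dd\mu)$ through multiplication by $V^{1/2}$. The restriction of $I$ to this space then converges in norm to the corresponding form of the Enneper model. By Lemma \ref{lem:enneper}, there are a subspace $\mathcal B_+$ of codimension two and a line $\mathcal B_-$ such that $\pm I(\chi)\geq c\|\chi\|^2$ on $\mathcal B_\pm$. For $f$ as above, the mixed term satisfies
\[
|I(\chi,f)|\leq C\|\chi\|\sum_{p\neq o}\e^{-(1-2\eta)\lambda d(o,p)}D_{op}^{1/2}=o(1)\|\chi\|\,\mathcal N(f)^{1/2}.
\]
Here we used that every edge on the path from $o$ to $p$ has length at most $d(o,p)$, and that $2(1-2\eta)>1+2\eta$. Thus $I$ is positive definite on $\mathcal B_+\oplus\mathcal A_+$ and negative definite on $\mathcal B_-\oplus\mathcal A_-$. We get $\Ind+\Nul\leq b+2$ and $\Ind\geq b+1$, and again $\Nul\geq1$ finishes the proof.
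\end{proof}

\section{Construction of the height differential}\label{sec:flat}

Fix $X$, $D$ and $m$ as in Theorem \ref{thm:main}. Put $n=2g+k-1$, and let $H$ be a large integer.

\subsection{A flat surface with handles}\label{subsec:graph}

We define a ribbon graph $\Gamma$ with a height function $y$. Its edges are vertical segments. At each vertex there is a cyclically ordered set of \emph{prongs}, pointing alternately up and down, and each edge occupies a prong at both of its ends.

The root $o$ has height $0$ and six prongs, at the angles $\pi/2+j\pi$ modulo $6\pi$. Three chains $C_1,C_2,C_3$ start from the prongs at angles $\pi/2$, $5\pi/2$ and $-\pi/2$. Each has $H+2n$ edges of length one. The first two ascend and their vertices have sign $+1$. The third descends and its vertices have sign $-1$. We prolong $C_1$ by $m-1$ further unit edges, changing the sign across each of them.

Each vertex other than $o$ has four prongs, called \emph{incoming}, \emph{spare}, \emph{opposite} and \emph{outgoing}. This is their counterclockwise order on $C_1$ and $C_2$, and their clockwise order on $C_3$. The chain, oriented away from $o$, uses the incoming and outgoing prongs. Thus the opposite prongs point down on $C_1,C_2$ and up on $C_3$.

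For $j=1,\dots,n$, we add an edge called the $j$-th \emph{band}. It starts from the opposite prong of the vertex of $C_3$ at height $-(H+2j)$. It ends at the opposite prong of the vertex at height $H+2j$, on $C_1$ if $j\in\{2,4,\dots,2g\}$ and on $C_2$ otherwise.

\begin{lemma}\label{lem:topology}
The ribbon graph $\Gamma$ has genus $g$ and $k$ boundary components.
\end{lemma}

\begin{proof}
Contract the chains to $o$. Going counterclockwise, we meet the ends of the bands on $C_1$ in increasing order, then those on $C_2$ in increasing order, and then those on $C_3$ in decreasing order. So two bands are linked exactly when one of them, numbered $i$, ends on $C_1$, the other, numbered $j$, ends on $C_2$, and $i>j$. The matrix of this relation has $g$ rows and is triangular and invertible on the columns $j=1,3,\dots,2g-1$. Hence the intersection form modulo two has rank $2g$. Finally, the Euler characteristic is $1-n=2-2g-k$.
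\end{proof}

Extend each unused prong to an infinite vertical ray. Since the prongs alternate, the height is monotone along each boundary component of the extended ribbon graph. So each component is a copy of the imaginary axis, and we attach to it the appropriate half plane $\{x\geq0\}$ or $\{x\leq0\}$. We obtain a Riemann surface with a holomorphic function $\zeta=x+\ii y$. The form $\dd\zeta$ has a double zero at $o$, simple zeros at the other vertices of $\Gamma$, and no other zeros. At $o$ we take the coordinate $w$ with $\zeta=w^3/3$ whose argument is one third of the cone angle. Then $C_1,C_2$ leave $o$ into $\{\im w>0\}$, and $C_3$ leaves into $\{\im w<0\}$.

For $s=2,3,4$, let
\[
R_s=\{|x|<s,\ |y|<H+2n+m+s\}.
\]
Each $R_s$ retracts onto $\Gamma$ and is homeomorphic to $\Sigma$.

\begin{proposition}\label{prop:embed}
If $H$ is large, there is a conformal embedding $R_4\to\Sigma$ that is a homotopy equivalence.
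\end{proposition}

\begin{proof}
If $n\leq1$, then $\Sigma$ is $\C$ or $\C^*$, and the claim follows from uniformization. Let $n\geq2$. The bands give a free basis of $\pi_1(R_4)$. By Lemma \ref{lem:topology}, we can choose an orientation-preserving embedding $f:R_4\to\Sigma$ that takes it to a basis of $\pi_1(\Sigma)$ independent of $H$. For a multicurve $C$, let $|C|$ be the sum of the cyclically reduced word lengths of its components.

The bands are the middle lines of $n$ disjoint rectangles $\{|x|<4,\ |y|<H\}$, and any representative of $C$ crosses these rectangles at least $|C|$ times. The metric that is Euclidean on the rectangles and zero elsewhere gives
\[
\EL_{R_4}[C]\geq\frac{(2H|C|)^2}{16nH}=\frac{H}{4n}|C|^2 .
\]
In $\Sigma$, fix a wedge of $n$ smooth loops representing the basis. Move it by small-time flows of finitely many vector fields that span the tangent spaces near it. Averaging over the times and using the Cauchy--Schwarz inequality, we find for any conformal metric of area $A$ a displaced wedge of length at most $C_0\sqrt A$. Hence $\EL_\Sigma[f(C)]\leq C_0^2|C|^2$, with $C_0$ independent of $H$. Theorem \ref{thm:kpt} applies once $H\geq4nC_0^2$.
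\end{proof}

We fix $H$ and regard $R_4$ as a subset of $\Sigma$.

\subsection{Extension to the compact surface}

We call the vertices of $\Gamma$ the \emph{old} zeros. Choose a finite-dimensional space $\mathcal W$ of meromorphic $1$-forms on $X$, with poles in $D$, such that the linear map
\begin{equation}\label{eq:W}
\mathcal W\ni\tau\mapsto\Big(\frac{\tau}{\dd w}(o),\ \Big(\int_e\tau\Big)_{e\text{ an edge of }\Gamma}\Big)
\end{equation}
is an isomorphism. This is possible because every class in $H^1(\Sigma,\C)$ is represented by such a form, and adding an exact form adjusts the primitive at the vertices and its derivative at $o$.

\begin{lemma}\label{lem:generic}
There is a meromorphic function $\zeta$ on $X$ with the following properties, after a small isotopy of $R_2$ that fixes the old zeros.
\begin{enumerate}[label=(\roman*)]
\item It extends the given function on $R_2$ and is holomorphic on $\Sigma$. At each point of $D$, the form $\dd\zeta$ has a pole of higher order than every element of $\mathcal W$.
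\item The other zeros of $\dd\zeta$, which we call \emph{new}, are simple, and $\zeta$ is not real at any of them.
\item Let $p,p'$ be new zeros and let $q\neq p$ and $q'\neq p'$ be any zeros. If $|\zeta(p)-\zeta(q)|=|\zeta(p')-\zeta(q')|$, then either $\{p,q\}=\{p',q'\}$, or $p=p'$ and $q,q'$ are old with $\zeta(q)=\zeta(q')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every component of $X\backslash\overline{R_3}$ meets $D$, because the inclusion in $\Sigma$ is a homotopy equivalence. By Theorem \ref{thm:runge}, we approximate the given function on $\overline{R_3}$ by a meromorphic function $\zeta_1$, with the difference vanishing to order four at the old zeros. A sufficiently close approximation of this kind differs from the given function on $R_2$ by composition with a conformal map close to the identity. To see this, extract roots near the old zeros and use the inverse function theorem elsewhere.

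Let $\mathcal L$ be the space of meromorphic functions with poles of order at most $l$ at $D$, and no other poles, that vanish to order four at the old zeros. For large $l$, the Riemann--Roch theorem allows us to prescribe the values of $\varphi\in\mathcal L$ at any four other points of $\Sigma$, or its derivative at any such point. We take $\zeta=\zeta_1+\varphi$ for a small generic $\varphi\in\mathcal L$. Then (i) holds, and the new zeros are simple by Sard's theorem.

Locally in $\mathcal L$, the critical value at a zero $p$ is a holomorphic function of $\varphi$, whose differential is evaluation at $p$. At a new zero it is therefore generically not real. If the equality in (iii) holds on an open subset of $\mathcal L$, then $\zeta(p)-\zeta(q)=c\,(\zeta(p')-\zeta(q'))$ there, for a constant $c$. Differentiating, we get
\[
\varphi(p)-\varphi(q)=c\,\big(\varphi(p')-\varphi(q')\big)\quad\text{for all }\varphi\in\mathcal L .
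\]
If $q$ is new, this forces $\{p,q\}=\{p',q'\}$. If $q$ is old, it forces $q'$ to be old, $p=p'$ and $c=1$, and then $\zeta(q)=\zeta(q')$. All other equalities fail generically, by real analyticity.
\end{proof}

Put $\theta=\dd\zeta$. The old zeros other than $o$ already have signs.

\begin{proposition}\label{prop:tree}
The new zeros can be given signs so that $\theta$ has an adapted tree with exactly $m-1$ negative edges.
\end{proposition}

\begin{proof}
The metric $|\theta|^2$ is complete and nonpositively curved, so a homotopy class of paths with fixed endpoints contains exactly one local geodesic. A reduced path in $\Gamma$ is a local geodesic, as its angles are at least $\pi$ on both sides. Since $\Gamma\to\Sigma$ is a homotopy equivalence, every local geodesic between old zeros lies in $\Gamma$. In particular, two old zeros are at distance at least $2$ unless a chain edge joins them. Also,
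\begin{equation}\label{eq:two}
\text{a new zero cannot have two saddle connections to old zeros with the same value of $\zeta$.}
\end{equation}
Indeed, two such connections would have the same direction. They would meet at the angle $2\pi$, and their union would be a local geodesic between old zeros that leaves $\Gamma$.

Collapse the old zeros to one vertex of the complete graph on $Z$, and take a minimal spanning tree of the result. Its edges are the \emph{new edges}. Together with the chain edges they form a tree $T$ on $Z$. Removing a new edge $e$ separates a set $Z_e$ of new zeros from the rest of $Z$, and $e$ is a shortest pair joining $Z_e$ to its complement. As in Corollary \ref{cor:mst}, every shortest path for such a pair is a saddle connection, so its length is the modulus of the difference of the values of $\zeta$. By Lemma \ref{lem:generic}(iii) and \eqref{eq:two}, $e$ is the \emph{only} shortest pair joining $Z_e$ to its complement.

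For a new edge $op$, the shortest path is unique by \eqref{eq:two}. By Lemma \ref{lem:generic}(ii), it leaves $o$ into one of the sets $\{\pm\im w>0\}$, and we give $p$ the corresponding sign. Every other new zero receives the sign of its neighbor in $T$ in the direction of $o$. Then all new edges are positive, and (T1) holds. The negative edges are the last $m-1$ edges of $C_1$.

It remains to check (T2). Let $e$ lie on the path between nonadjacent zeros $p,q$. If $e$ is new, then $|e|<d(p,q)$ by the uniqueness just proved. If $e$ is a chain edge, then $|e|=1$, and it suffices to show $d(p,q)\geq2$. We know this when $p,q$ are old. Otherwise the path contains a new edge $e'$ with an old endpoint. New zeros lie outside $R_2$, so $2\leq|e'|<d(p,q)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We look for an expansion of $\theta$ that satisfies the period conditions of Proposition \ref{prop:rep}.

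Let $\tau\in\mathcal W$ be small. By the normal form for coalescing critical points \cite{CFU}, there is a coordinate $w_\tau$ near $o$, holomorphic in $\tau$ and with $w_0=w$, such that
\[
\theta+\tau=\big(w_\tau^2+s(\tau)\big)\dd w_\tau .
\]
Continue $o$ as the point $w_\tau=0$, and continue the other old zeros as simple zeros of $\theta+\tau$. Let $\pi_e(\tau)$ be the integral of $\theta+\tau$ along the continued edge $e$ of $\Gamma$. The differential of $\tau\mapsto(s,(\pi_e))$ at $0$ is the isomorphism \eqref{eq:W}. So $s$ and the $\pi_e$ can be prescribed freely near their initial values.

To the $j$-th band we associate three edges: the band itself and the two edges of $C_3$ that precede its endpoint. These triples are disjoint. Let $t\in(\R^3)^n$ assign a real number $t_e$ to each of these edges, and put $t_e=0$ on the others. For bounded $t$ and large $\lambda$, define $\theta_{\lambda,t}=\lambda(\theta+\tau)$ by
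\[
s(\tau)=(a/\lambda)^{2/3},\qquad\pi_e(\tau)=\pi_e(0)+t_e/\lambda .
\]
We use the signs from Proposition \ref{prop:tree} and \eqref{eq:split}. The imaginary parts of the $\pi_e$ are unchanged and $\Gamma$ carries the homology of $\Sigma$. Hence $\im\theta_{\lambda,t}$ is exact.

\begin{proposition}\label{prop:period}
There are $a>0$ and a closed ball $\mathcal B\subset(\R^3)^n$ such that, for every large $\lambda$, the form $\Omega$ of $\theta_{\lambda,t}$ has trivial monodromy for some $t\in\mathcal B$.
\end{proposition}

\begin{proof}
The group $\pi_1(\Sigma)$ is generated by the loops that leave $o$ along $C_3$, cross the $j$-th band, and return along $C_1$ or $C_2$. We base them at the middle of the first edge of $C_3$, and denote their monodromies by $M_j(\lambda,t)$. These are continuous in $t$ by Lemma \ref{lem:omega}(c).

We first compute the limit as $\lambda\to\infty$. Represent each edge $e$ by a vertical segment of half its height, a horizontal segment of signed length $t_e$, and a second vertical segment. Pass around the vertices along arcs of fixed radius. On bounded regions around the vertices, $\omega$ converges to the solution of the model, by \eqref{eq:model}. On the vertical segments, $\Omega$ decays exponentially with the distance to the nearer vertex, by Lemma \ref{lem:omega}(a). On the horizontal segment, $\Omega\to E_1\dd x$. Hence the transport converges, uniformly for bounded $t$, to a product of factors $\exp(t_eE_1)$ and transports between the infinite ends of vertical rays in the models.

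Let $Y_j(t)$ be the limit from the base point along $C_3$ to the middle of the $j$-th band, including the horizontal segment of the band. It involves only Scherk models and does not depend on $a$. The relevant parts of $C_1$ and $C_2$ are mirror images of $C_3$ with opposite signs. By \eqref{eq:mirror}, the corresponding limit along either of them is $Y_j(0)$. Therefore
\[
M_j(\lambda,t)\to Y_j(t)\,Y_j(0)^{-1}B_j(a),
\]
where $B_j(a)$ is a transport between two rays of the Enneper model. By Lemma \ref{lem:enneper}, $B_j(a)$ tends to the identity as $a\to0$.

We claim that $\Phi(t)=\big(Y_j(t)Y_j(0)^{-1}\big)_{j=1}^n$ has invertible differential at $0$. Since $Y_j$ depends only on the first $j$ triples, the differential is block triangular. The columns of its $j$-th diagonal block are three Killing fields of $\HH^2$. Each generates the translation in the direction $e_1$ of the limiting frame at the middle of an edge of the $j$-th triple.

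In the Scherk model $z\dd z$, we have $\omega_x=0$ on the four vertical rays from the origin. By \eqref{eq:frame}, $F$ maps them to geodesic segments of positive length orthogonal to $e_1$. Consecutive segments are perpendicular, because $\dd F$ is conformal or anticonformal at the origin. Thus, at $t=0$, the band and the last chain edge before it develop into one geodesic $\gamma$. Their Killing fields translate along two distinct perpendiculars to $\gamma$, so they are independent, and reflection in $\gamma$ reverses both. The preceding edge develops into a segment perpendicular to $\gamma$. The axis of its Killing field is the perpendicular bisector of this segment, which is disjoint from $\gamma$. Reflection in $\gamma$ does not reverse this field. The three fields are therefore independent, and the claim follows.

Choose a closed ball $\mathcal B$ around $0$ on which $\Phi$ is an embedding. By degree theory, every continuous map that is uniformly close enough to $\Phi$ on $\mathcal B$ takes the value $\Phi(0)=(1,\dots,1)$. We first choose $a$ small and then $\lambda$ large.
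\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $t(\lambda)\in\mathcal B$ by Proposition \ref{prop:period}; if $n=0$, there is nothing to choose. By Proposition \ref{prop:rep}, the signed differential $\theta_\lambda=\theta_{\lambda,t(\lambda)}$ defines a complete proper conformal minimal immersion of $\Sigma$ with finite total curvature. The family $\theta_\lambda$ is an expansion of $\theta$, and Proposition \ref{prop:tree} provides an adapted tree with $m-1$ negative edges. By Theorem \ref{thm:index}, for large $\lambda$ the index is $m$ and the null space is $\R\nu$.
\end{proof}

\begin{remark}\label{rem:nodal}
The Jacobian of $F$ has the sign of $\nu$. The restrictions of $\nu$ to its nodal domains span a subspace of $\mathcal H$ on which $Q$ vanishes, so there are at most $\Ind+\Nul=m+1$ such domains. As $\nu$ takes both signs, there are exactly two when $m=1$.
\end{remark}

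\section{Horizontal catenoids and \texorpdfstring{$k$}{k}-noids}\label{sec:noids}

For $k\geq2$, let $\mathcal R_k$ be the space of rational functions $\zeta$ of degree $k$ that preserve the upper and lower half planes. It is identified with the space of Blaschke products of degree $k$, so it is path connected. Each $\zeta\in\mathcal R_k$ has $k$ simple poles on $\R\cup\{\infty\}$, and no critical point on this circle.

Let $D$ be the set of poles and let $\theta=\lambda\dd\zeta$ with $\lambda>0$. Give each zero the sign of its imaginary part. Then $\omega$ is odd under conjugation and positive on the upper half plane. Let $\Sigma^+$ be the closed upper hemisphere minus $D$. A solution of \eqref{eq:frame} on $\Sigma^+$ extends by $\mathcal F(\bar z)=\mathcal F(z)$, in view of \eqref{eq:mirror}. So the monodromy is trivial, and we obtain a minimal immersion $\Psi_{\lambda\zeta}$ symmetric across $\HH^2\times\{0\}$. The poles of $\theta$ are double, so the ends are asymptotic to vertical planes \cite{HNST,HMR}. For $k=2$ these surfaces are horizontal catenoids \cite{HNST}, and $\theta^2/4$ is the Hopf differential computed in \cite[Section 7]{LLX}.

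\begin{lemma}\label{lem:embedded}
If $\zeta$ ranges over a compact subset of $\mathcal R_k$, then $\Psi_{\lambda\zeta}$ is an embedding for all large $\lambda$.
\end{lemma}

\begin{proof}
The height is positive in the interior of $\Sigma^+$, so it suffices to show that $F$ is injective on $\Sigma^+$. Along each of the $k$ boundary intervals we have $\omega=0$, and $\omega_y>0$ by Hopf's lemma. The image of the interval is parameterized by arclength $x$ and has curvature vector $-\omega_ye_2$. The critical values of $\lambda\zeta$ are at distance at least $c\lambda$ from $\R$. Hence Lemma \ref{lem:omega}(a) gives $\int\omega_y\dd x<1/2$ for large $\lambda$. By Lemma \ref{lem:curve}, the image is a bi-Lipschitz embedded line. It bounds a convex region on the side of $-e_2$, while $F$ maps a one-sided neighborhood of the interval homeomorphically to the side of $e_2$.

Glue these $k$ convex regions to $\Sigma^+$. We obtain a simply connected surface with a local homeomorphism to $\HH^2$, and we pull back the hyperbolic metric. On $\Sigma^+$ this metric is at least $\dd x^2$. An excursion into a convex region changes $x$ by at most twice its length. So a divergent path of finite length eventually stays in $\Sigma^+$, with $x$ convergent and $y\to+\infty$. The part of $\Sigma^+$ where $y$ is large consists of $k$ half planes. On each of them the frame converges exponentially as $y\to+\infty$, locally uniformly in $x$, to the frame of a complete unit speed geodesic. The metric completion is therefore a complete simply connected hyperbolic surface with geodesic boundary. Such a surface develops injectively onto a convex set \cite[Section I.1.4]{CEG}.
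\end{proof}

\begin{proposition}\label{prop:noids}
For $1\leq m\leq k-1$ there is $\zeta_m\in\mathcal R_k$ such that $\Psi_{\lambda\zeta_m}$ has index $m$ for all large $\lambda$.
\end{proposition}

\begin{proof}
Choose $x_1<\dots<x_{k-1}$ such that $m-1$ of the consecutive gaps equal $3$ and the others equal $1/k$. The long gaps divide the indices into $m$ clusters. Take $k$ copies of the upper half plane, and glue the $j$-th to the $(j+1)$-st crosswise along the vertical ray above $x_j+\ii$. The result is a disk with a proper map of degree $k$ to the upper half plane. Uniformization and reflection give $\zeta_m\in\mathcal R_k$, with critical points $p_j,\bar p_j$ and critical values $x_j\pm\ii$.

Let $T$ consist of all edges $p_jp_{j+1}$, the edges $\bar p_j\bar p_{j+1}$ within clusters, and one edge $p_j\bar p_j$ for each cluster. This is a tree of saddle connections with $m$ negative edges, each of length $2$. Distances are bounded below by the differences of the critical values. So a negative pair is at distance at least $2$, and at distance more than $3$ if it involves two clusters. A positive pair whose path in $T$ contains a negative edge involves two clusters, and so is at distance at least $3$. Thus $T$ is adapted, and Theorem \ref{thm:index} applies.
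\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedded}]
Take a compact path in $\mathcal R_k$ through $\zeta_1,\dots,\zeta_{k-1}$, and fix $\lambda$ so large that Lemma \ref{lem:embedded} and Proposition \ref{prop:noids} apply. This gives the required family.

Along the path, $V\dd\mu$ varies continuously on compact sets by Lemma \ref{lem:omega}(c), and $V$ is uniformly small near the poles by Lemma \ref{lem:omega}(a). Using compactly supported test functions, we see that $\Ind$ is lower semicontinuous. The sum $\Ind+\Nul$ is upper semicontinuous. Indeed, along a convergent sequence of parameters, take subspaces of a fixed dimension on which $Q\leq0$, with bases orthonormal in $L^2(V\dd\mu)$. These bases are bounded in $\mathcal H$, and no mass escapes to the poles. A subsequence therefore converges to an orthonormal set on whose span the limiting form is nonpositive.

If the nullity were one along the whole path, the index would be constant. For $k\geq3$ it is not, so some member of the family has nullity at least two. On the interior of $\Sigma^+$ we have $\nu>0$ and $Q(\nu\phi)=\int\nu^2|\nabla\phi|^2\dd\mu$ for compactly supported $\phi$. By approximation, every odd $L^2$ Jacobi field is a multiple of $\nu$. Hence this member has a nonzero even $L^2$ Jacobi field. It decays exponentially, as noted in Appendix \ref{app:hess}.
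\end{proof}

\appendix

\section{Estimates for the sinh-Gordon equation}\label{app:decay}

\begin{proof}[Proof of Lemma \ref{lem:omega}]
For a solution of \eqref{eq:sg}, the function $|\omega|$ is a weak subsolution. On a flat disk $\{|\zeta|<r\}$, the function $K-\log(r^2-|\zeta|^2)$ is a supersolution if $K=K(r)$ is large. Thus $|\omega|\leq C(r)$ at distance at least $r$ from $Z$.

A point at distance $\rho\geq2$ from $Z$ is the center of an immersed square of half-side $\ell=(\rho-1)/\sqrt2$ on which $|\omega|\leq C(1)$. Since $\Delta|\omega|\geq|\omega|$, comparison with $C(1)(\cosh x+\cosh y)/\cosh\ell$ gives $|\omega|\leq C\e^{-\rho/2}$ at the center. Interior estimates bound the derivatives. This proves (a).

Part (b) holds because the singularities cancel and the right side of \eqref{eq:sg} is increasing. Together with (a), it gives uniqueness.

Near $p\in Z$, the function $v=\omega+\varepsilon_p\log|\theta/\dd z|$ satisfies
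\[
4v_{z\bar z}=A\e^{2v}-B\e^{-2v},\qquad\{A,B\}=\big\{\tfrac14,\ \tfrac14|\theta/\dd z|^4\big\}.
\]
The right side is at least $-B$ where $v\geq0$, and at most $A$ where $v\leq0$. Hence a bound for $v$ on a circle around $p$ gives a bound inside. We thus have local bounds, for all derivatives, that depend only on local data. Compactness and uniqueness give (c).

For existence, choose a compactly supported $\omega_0$ with the prescribed singularities. The equation for $\omega-\omega_0$ has smooth coefficients and is the Euler--Lagrange equation of a convex coercive functional. Solve it with zero boundary values on a smooth exhaustion of $\Sigma$, and pass to the limit using the local bounds.
\end{proof}

\section{A Hessian inequality}\label{app:hess}

Following Ejiri and Micallef \cite{EM}, we solve a $\bar\partial$-equation that makes a normal variation conformal. We use complex variations, as in \cite{MM}. Below, $\partial$ and $\bar\partial$ are the derivatives in $\zeta$ and $\bar\zeta$, we abbreviate $s=\sinh\omega$ and $c=\cosh\omega$, and $Q$ is extended as a Hermitian form.

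\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\mathcal E$ be the complex span of the solutions $f\in\mathcal H$ of $\Delta f=(1-\varkappa V)f$ with $0<\varkappa\leq1$. It has dimension $\Ind+\Nul$, and $Q\leq0$ on it. Since $V\to0$ at infinity, the comparison on squares in Appendix \ref{app:decay} shows that its elements decay exponentially in the flat distance, together with their derivatives.

For $f\in\mathcal E$, the $(0,1)$-form $-2f\bar\partial\nu\dd\bar\zeta$ therefore extends smoothly to $X$. Near a zero, $1-\varepsilon_p\nu$ is $|\theta/\dd z|^2$ times a smooth function, so this form is $\theta/\dd z$ times a smooth form. It defines a class in $H^1(X,\mathcal O(-Z))$, a space of dimension $\deg Z+g-1$. It suffices to show that $f\in\C\nu$ whenever this class vanishes.

In that case there is a smooth function $\xi$ on $X$, equal to $\theta/\dd z$ times a smooth function near each zero, such that
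\[
\bar\partial\xi=-2c^{-2}f\,\bar\partial\omega .
\]
We integrate by parts, using $\partial\bar\partial\omega=sc/4$ and $\partial\bar\partial\log c^2=2c^{-2}|\partial\omega|^2+s^2/2$. The $1$-forms to which Stokes' theorem is applied are smooth across $Z$ and $D$, so there are no boundary terms. With all integrals taken against $\mu$, we get
\begin{align*}
4\int|\partial f-\xi\,\partial\omega|^2&=\int\Big(|\nabla f|^2-16c^{-2}|\partial\omega|^2|f|^2+2sc\re(f\bar\xi)+4|\partial\omega|^2|\xi|^2\Big),\\
2\int c^{-2}|\partial(c^2\xi)|^2&=2\int c^2\Big(|\bar\partial\xi|^2-|\xi|^2\,\partial\bar\partial\log c^2\Big)\\
&=\int\Big(8c^{-2}|\partial\omega|^2|f|^2-4|\partial\omega|^2|\xi|^2-s^2c^2|\xi|^2\Big).
\end{align*}
Since $V=8c^{-2}|\partial\omega|^2$, it follows that
\[
Q(f)=\int\Big(4|\partial f-\xi\,\partial\omega|^2+2c^{-2}|\partial(c^2\xi)|^2+|f-sc\,\xi|^2\Big).
\]
As $Q(f)\leq0$, all three terms vanish. So $\phi=c^2\xi$ is antiholomorphic on $\Sigma\backslash Z$, and $f=\phi\nu$. The function $\phi$ is bounded near $D$, and it is bounded near $Z$ because $|\nu|=1$ on $Z$. Hence it is constant.
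\end{proof}

\end{document}
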